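\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sg}{{}^{\sigma}\!g}

\title{Rationality of Huygens Potentials on Minkowski Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Hadamard's problem for the operators $\Box+u$ on Minkowski space of any dimension $d$, where $u$ is an arbitrary smooth function of space and time. Comparing the fields over which the recursion for the Hadamard coefficients is defined at the two ends of a light ray, we show that Huygens' principle forces $u$ to be rational. We then prove that the principle holds if and only if $u$ comes from a locus configuration in $\C^{d+2}$ whose Baker-Akhiezer function has length at most $(d-4)/2$. As a consequence, every such operator is carried to one of the operators of Chalykh, Feigin and Veselov by a complex conformal transformation.
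\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hyperbolic equation of second order obeys Huygens' principle when its fundamental solutions are carried by the light cone, so that a sharp signal leaves no tail. Hadamard showed that the dimension $d$ of space-time must then be even and at least $4$, and he asked for all such equations \cite{Had,Gun}. Much of the work on this problem concerns the operators
\begin{equation}\label{op}
\Box+u(x_0,x_1,\dots,x_{d-1}),\qquad \Box=\partial_0^2-\partial_1^2-\dots-\partial_{d-1}^2 .
\end{equation}
Locally, these account for all wave operators with a potential on conformally flat space-times.

For $d=4$ only $u=0$ is possible \cite{Mat}. Stellmacher found nontrivial examples for $d\geq6$ \cite{Ste}, and the potentials depending on one coordinate were determined by Lagnese and Stellmacher \cite{LagSte,Lag}. Berest and Veselov attached examples to all finite Coxeter groups \cite{BerVes94}. Berest and Loutsenko constructed homogeneous potentials in two variables \cite{BerLou}, and Berest proved that their list is complete in that class \cite{Ber}.

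These constructions were unified by Chalykh, Feigin and Veselov \cite{CFV}. Let $\A$ be a finite set of pairwise non-proportional, non-null vectors in a complex Euclidean space, with positive integer multiplicities $m_A$. It is called a \emph{locus configuration} if, for all $A\in\A$ and $1\leq q\leq m_A$,
\begin{equation}\label{locus}
\sum_{B\neq A}\frac{m_B(m_B+1)\ip BB\ip AB^{2q-1}}{\ip BX^{2q+1}}=0\qquad\text{on }\ \ip AX=0 .
\end{equation}
The associated potential is
\[
u_\A(X)=\sum_{A\in\A}\frac{m_A(m_A+1)\ip AA}{\ip AX^2}.
\]
It is shown in \cite{CFV} that these potentials and their affine analogues give Huygens operators in large even dimensions; see also \cite{ChaVes} for time-dependent examples. The converse is proved in \cite{CFV} under two hypotheses: the Hadamard series terminates, as it must when $u$ is independent of time, and all its coefficients are rational. It is conjectured there that the second hypothesis is superfluous. Related results of Berest and Veselov describe the singularities of potentials that are assumed to be meromorphic \cite{BerVes98}.

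This paper treats \eqref{op} with neither hypothesis. For a general potential, Huygens' principle says only that one Hadamard coefficient vanishes on the light cone. The series need not terminate, and the singularities of $u$ need not be hyperplanes. To describe the answer, write $x\cdot x=-x_0^2+x_1^2+\dots+x_{d-1}^2$, and give $\C^{d+2}=\{(X_-,x,X_+)\}$ the form $\ip XX=x\cdot x-X_-X_+$. We prove in Theorem \ref{main} that, for even $d\geq4$, the operator \eqref{op} obeys Huygens' principle exactly when
\[
u(x)=u_\A(1,x,x\cdot x)
\]
for a locus configuration $\A\subset\C^{d+2}$ with $d\geq 2\ell(\A)+4$. Here $\ell(\A)\leq\sum m_A$ is the length of the Baker-Akhiezer function of $\A$, recalled in \S\ref{dimension}.

The main difficulty is to show that a locally defined potential is rational. Our argument has a loose parallel in the proof by Fathizadeh, Ghorbanpour and Khalkhali of the rationality of the spectral action for Robertson-Walker metrics \cite{FGK}. There a recursion confines the heat coefficients to an explicit algebra, and a symmetry then removes the unwanted generators. Here we work with fields of functions. The Hadamard recursion is read at both ends of a light ray, and the role of the symmetry is played by conjugations of the differential field generated by $u$.

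In \S\ref{coordinates} we derive the recursion and a composition formula in light-cone coordinates, and we check the cases $d=4,6$ against the classical results. In \S\ref{separation} we express the coefficients through the derivatives of $u$ at the two end points of the ray. In \S\ref{conjugates} we conjugate the potential at one end and study the poles that this creates. Rationality is proved in \S\ref{rationality} and the classification in \S\ref{problem}. The results are summarized in \S\ref{conclusions}.

\section{The Wave Operator in Light-Cone Coordinates}\label{coordinates}

Put $d=2M+4$, $w=x_0+x_{d-1}$, $s=x_0-x_{d-1}$ and $y=(x_1,\dots,x_{d-2})$. For $x=(w,s,y)$ we have
\[
x\cdot x=y\cdot y-ws,\qquad \Delta=-\Box=\Delta_y-4\partial_w\partial_s ,
\]
and we set $L=\Delta-u$. The derivative along a vector $e$ is written $\partial_e$. Until \S\ref{smooth}, $u$ is holomorphic on a ball in $\C^d$, which we replace by smaller balls whenever convenient.

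\subsection{Hadamard's criterion.}\label{criterion}

Let $v=x-\xi$, $\Gamma=v\cdot v$ and $E=\sum v_i\,\partial/\partial x_i$. The Hadamard coefficients are the holomorphic solutions of
\begin{equation}\label{had}
U_0=1,\qquad (E+\nu)U_\nu(x,\xi)=LU_{\nu-1}(x,\xi).
\end{equation}
Thus $U_1=-\int_0^1u(\xi+tv)\,dt$. By induction, the Taylor coefficients of $U_\nu$ at $x=\xi$ are polynomials over $\Q$ in the derivatives of $u$ at $\xi$. Moreover $U_\nu$ has degree $\nu$ in $u$, with top part $U_1^\nu/\nu!$. Set
\[
V=\sum_{\nu=0}^Mc_\nu U_\nu\Gamma^\nu,\qquad c_\nu=\frac{(M-\nu)!}{4^\nu M!}.
\]
The identity $L(W\Gamma^{a})=\Gamma^aLW+4a\Gamma^{a-1}(E+a+M+1)W$ gives
\begin{equation}\label{LV}
L(V\Gamma^{-M-1})=c_M\Gamma^{-1}(E+M+1)U_{M+1}.
\end{equation}
It also shows that $V$ is determined modulo $\Gamma^{M+1}$ by two properties: $V(\xi,\xi)=1$, and $L(V\Gamma^{-M-1})$ has at most a simple pole.

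Hadamard's criterion \cite{Had,Gun} states that Huygens' principle holds if and only if
\begin{equation}\label{crit}
U_{M+1}(x,\xi)=0\qquad\text{whenever }\ \Gamma=0 .
\end{equation}
In that case we call $u$ a \emph{Huygens potential}. The retarded and advanced fundamental solutions are then a constant times $V\delta^{(M)}(\Gamma)$ on the two halves of the cone. On the diagonal, \eqref{crit} is a universal equation of the form
\begin{equation}\label{diag}
u^{M+1}=\text{a polynomial of degree at most $M$ in $u$ and its derivatives.}
\end{equation}

Let $\gamma$ be a complex conformal map, with $\Gamma(\gamma x,\gamma\xi)=\Omega(x)\Omega(\xi)\Gamma(x,\xi)$. Then $\Delta(\Omega^{M+1}\psi\circ\gamma)=\Omega^{M+3}(\Delta\psi)\circ\gamma$. Hence $\Omega^2\,u\circ\gamma$ is again a Huygens potential, and its amplitude is $V(\gamma x,\gamma\xi)$ modulo $\Gamma^{M+1}$.

\subsection{The dimensions four and six.}

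If $M=0$, then \eqref{diag} reads $u=0$. If $M=1$, we have $U_2=\frac12U_1^2-\int_0^1t(1-t)\Delta u(\xi+tv)\,dt$. Expanding \eqref{crit} to second order gives
\[
\Delta u=3u^2,\qquad 2u\,\partial_n^2u=3(\partial_nu)^2\quad\text{for all null }n .
\]
So if $u\neq0$, the Hessian of $u^{-1/2}$ is a multiple of the metric, and $u=2\ip AA/\ip AX^2$ with $X=(1,x,x\cdot x)$. These are the conformal images of Stellmacher's potential $2/x_1^2$. From now on $M\geq1$.

\subsection{The recursive formulas.}

Let $u$ be a Huygens potential. We parametrize the \emph{null pairs} $(x,\xi)$, those with $\Gamma=0$, by
\[
x=\xi+r\,n(\eta),\qquad n(\eta)=(\eta\cdot\eta,1,\eta),\qquad \eta\in\C^{d-2}.
\]
For $r\neq0$ we may also use the coordinates $(s_x,y_x,\xi)$, and $\nabla_w$ denotes $\partial/\partial w_\xi$ in these coordinates. For any pair, $\Gamma=-r\varphi$ with $r=v_s$ and $\varphi=v_w-v_y\cdot v_y/r$. Define
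\[
\chi_j(\varphi)=\delta^{(M-j)}(\varphi)\quad(j\leq M),\qquad \chi_j(\varphi)=\frac{\varphi_+^{\,j-M-1}}{(j-M-1)!}\quad(j>M).
\]
Then
\begin{equation}\label{chi}
\chi_j'=\chi_{j-1},\qquad \frac{\varphi^i}{i!}\,\chi_{j-i}=\binom{j-M-1}{i}\chi_j .
\end{equation}
For $a$ independent of $w_x$, direct differentiation gives
\[
\Delta(r^{-M-1}a\chi_j)=r^{-M-1}\big(r^{-2}\Delta_\eta a\,\chi_j-4\partial_ra\,\chi_{j-1}\big).
\]
Expand $u$ in powers of $\varphi$. We find that $r^{-M-1}\sum\psi_j\chi_j$, with $\psi_j$ independent of $w_x$, is annihilated by $L$ if and only if
\begin{equation}\label{rec}
4\partial_r\psi_{j+1}=r^{-2}\Delta_\eta\psi_j-\sum_{i\geq0}\binom{j-M-1}{i}(\partial_w^iu)(\xi+rn(\eta))\,\psi_{j-i}
\end{equation}
for all $j$.

Write $V\chi_0=\sum g_j\chi_j$. Thus $g_j=(-1)^j\binom Mj\partial_w^jV$ on null pairs for $0\leq j\leq M$, and $g_j=0$ otherwise. The sequence $g$ solves \eqref{rec}, with $g_0=1$ and $g_1=rU_1/4$.

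\subsection{A composition formula.}

\begin{proposition}
On null pairs,
\begin{equation}\label{sym}
g_j(x,\xi)=\sum_{i+m=j}(-1)^i\binom{j-M-1}{m}(\nabla_w^mg_i)(\xi,x).
\end{equation}
Let $x$, $x'=(w',s',y')$ and $\xi$ lie on a null line, and put $\tau=(s_x-s')(s'-s_\xi)/(s_x-s_\xi)$. Then for all $N\geq0$,
\begin{equation}\label{comp}
g_N(x,\xi)=\sum_{i+j+l+m=N}(-1)^i\binom{N-M-1}{m}\frac{\tau^l}{4^l\,l!}\,
\Delta_{y'}^l\big[(\nabla_w^mg_i)(x',x)\,g_j(x',\xi)\big].
\end{equation}
\end{proposition}

\begin{proof}
After a translation the ball has a real center. By analytic continuation it suffices to treat real points with $s_\xi<s'<s_x$. The retarded fundamental solution $\mathcal E(x,\xi)$ equals the advanced one at $(\xi,x)$. Hence
\[
\sum g_j(x,\xi)\chi_j(\varphi)=\sum(-1)^ig_i(\xi,x)\chi_i(\varphi).
\]
The function $g_i(\xi,x)$ depends on $w_x$. Expanding it in $\varphi$ and using \eqref{chi} gives \eqref{sym}.

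If we cut off $\mathcal E(\cdot,\xi)$ to the region $s>s'$ and apply $L$, we obtain $-4\delta(s-s')\partial_w\mathcal E(\cdot,\xi)$. Retarded solutions are unique, so
\[
\mathcal E(x,\xi)=\mathrm{const}\int\mathcal E(x,x')\,\partial_{w'}\mathcal E(x',\xi)\,dw'\,dy' .
\]
We use the amplitudes $(-1)^ig_i(x',x)$ and $g_j(x',\xi)$, which do not involve $w'$. The two phases add up to $\varphi-|y'-y_0|^2/\tau$, where $y_0$ is the $y$-coordinate of the point of the segment $[\xi,x]$ at level $s'$. The integral in $w'$ is therefore $\chi_i*\chi_j'=\chi_{i+j-M-1}$, evaluated at this sum. For analytic $h$ and small $\varphi$, integration of the Taylor series of $h$ gives
\[
\int h(y')\,\chi_{j-M-1}\Big(\varphi-\frac{|y'-y_0|^2}{\tau}\Big)dy'
=(\pi\tau)^{M+1}\sum_{l\geq0}\frac{\tau^l}{4^l\,l!}\Delta^l_{y'}h(y_0)\,\chi_{j+l}(\varphi).
\]
Finally we expand in $w_x$ as before. This gives \eqref{comp} up to a constant factor, and the case $N=0$ shows that the factor is $1$.
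\end{proof}

\section{Separation of the End Points}\label{separation}

Let $F_0$ be the countable field generated over $\Q(x)$ by $u$ and its derivatives. Let $F$ be the field that they generate over $\C(x)$. Evaluating the elements of $F_0$ at $x$ or at $\xi$ gives two fields $F_x$ and $F_\xi$ of functions on null pairs. Both $F_x(r,\eta)$ and $F_\xi(r,\eta)$ are closed under differentiation.

\subsection{The general solution of the recursion.}

Given functions $f_j(\eta)$ for $j\geq a$, we solve \eqref{rec} by successive integration, starting from $\psi_j=0$ for $j<a$. We work with convergent Laurent series in $r$, with $\log r$ adjoined, and we take $f_j$ as the constant term of $\psi_j$. The result has the form
\[
\psi_j=(\T f)_j=\sum_{m\geq0}\T_{j,m}f_{j-m},\qquad \T_{j,0}=1,\qquad \T_{j,1}=g_1-\frac{\Delta_\eta}{4r}.
\]
Here $\T_{j,m}$ is a differential operator in $\eta$ of order at most $2m$, and it depends polynomially on $j$. The coefficients of its expansion in $r$ lie in $F_\xi[\eta]$.

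\begin{lemma}\label{Tlemma}
The coefficients of $\T_{j,m}-g_m$ belong to the differential field $\mathbb L_m$ generated over $F_\xi(r,\eta)$ by $g_1,\dots,g_{m-1}$. In particular, no logarithms occur.
\end{lemma}

\begin{proof}
Apply $\partial_{w_\xi}^b\partial_{y_\xi}^\alpha$ to $r^{-M-1}\sum g_j\chi_j$, and divide by $(-1)^b2^{|\alpha|}$. We have $\partial_{w_\xi}\varphi=-1$ and $\partial_{y_\xi}\varphi=2\eta$. So we obtain a solution $\psi$ of \eqref{rec} that starts at $a=-b-|\alpha|$ and satisfies
\[
\psi_a=\eta^\alpha,\qquad \psi_{a+m}-\eta^\alpha g_m\in\mathbb L_m .
\]
Its constant terms $f_j$ lie in $F_\xi[\eta]$. Suppose the lemma is known for indices less than $m$. Then $\psi=\T f$ shows that $(\T_{a+m,m}-g_m)\eta^\alpha\in\mathbb L_m$ whenever $a\leq-|\alpha|$. An operator of order at most $2m$ is determined by its values on the monomials with $|\alpha|\leq2m$. This proves the claim for $j\leq-m$. Polynomial dependence on $j$ gives it for all $j$.
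\end{proof}

\subsection{The two fields of definition.}

\begin{proposition}\label{sep}
Each $g_j$ belongs to the field generated by $F_x$, $F_\xi$, $r$ and $\eta$. Moreover, there is $G\in F(\eta)$ such that
\begin{equation}\label{G}
\partial_{n(\eta)}G(x,\eta)=-\tfrac14u(x),\qquad g_1=G(x,\eta)-G(\xi,\eta).
\end{equation}
\end{proposition}

\begin{proof}
The differential field generated by $F_x$, $F_\xi$, $r$, $\eta$ and the $g_j$ is countable. Choose a point $(\xi^0,r^0,\eta^0)$, with $r^0$ small, at which none of its nonzero elements has a zero or a pole. Evaluation at this point embeds the field in $\C$, and we identify it with its image.

Fix $\xi=\xi^0$. Let $\mathcal V_a$ be the space of solutions of \eqref{rec} in $\C[[r-r^0,\eta-\eta^0]]$ with $\psi_j=0$ unless $a\leq j\leq M$. Since $g\in\mathcal V_0$, there is a largest $a$ with $\mathcal V_a\neq0$. For this $a$, the map $\psi\mapsto\psi_a$ is injective on $\mathcal V_a$.

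The space $\mathcal V_a$ has two descriptions by linear equations, each equation involving finitely many unknowns. In the first, the unknowns are the Taylor coefficients of $\psi$. By \eqref{rec}, the equations are defined over $F_x(r,\eta)$. For the second, write $\psi=\T f$ with uniquely determined $f_j\in\C[[\eta-\eta^0]]$. The conditions are $(\T f)_j=0$ for $j>M$. A convergent Laurent series in $r$ vanishes to infinite order at $r^0$ if and only if all its Laurent coefficients vanish. So these conditions on the Taylor coefficients of $f$ are defined over $F_\xi(\eta)$.

The series $\psi_a=f_a$ is common to both descriptions. By injectivity, its Taylor coefficients span all the other unknowns, regarded as linear forms on $\mathcal V_a$. List them in order of increasing degree, and discard each one that depends linearly on its predecessors. This leaves a basis. Let its first member be the coefficient of $(\eta-\eta^0)^\beta$. Let $\psi=\T f$ be the element of $\mathcal V_a$ on which this member equals $1$ and the other members vanish. The expansion of an unknown in the basis follows linearly from the equations, so it has coefficients in their field of definition. Hence the Taylor coefficients of $\psi$ lie in $F_x(r,\eta)$, and those of $f$ lie in $F_\xi(\eta)$.

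Now take the coefficient of $(\eta-\eta^0)^\beta$ in $\psi_{a+m}=(\T f)_{a+m}$ at $r=r^0$. Since $f_a$ has no terms of lower degree, the product $g_mf_a$ contributes exactly $g_m$. Lemma \ref{Tlemma} and induction on $m$ give the first assertion.

For $m=1$ the equation is $g_1f_a=(\psi_{a+1}+\Delta_\eta\psi_a/4r)-f_{a+1}$. Hence $g_1=q-q'$ with $q\in F_x(r,\eta)$ and $q'\in F_\xi(\eta)$. At fixed $\xi$ we have $\partial_rq=\partial_rg_1=-u(x)/4$. Regard $q$ as a function of $(x,r,\eta)$, and put $G(x,\eta)=q(x,s_x-c,\eta)$ for a generic constant $c$. Then $\partial_nG=-u/4$. Integration along the ray gives the second formula in \eqref{G}.
\end{proof}

\section{Conjugate Potentials}\label{conjugates}

\subsection{Functions that are rational on null lines.}

We recall Kronecker's criterion. A series $\sum a_it^i$ over a field is rational if and only if the determinants $H_m=\det(a_{i+j})_{0\leq i,j\leq m}$ vanish for all large $m$. For a nonzero fraction $N/D$ in lowest terms, the least $\rho$ such that $H_m=0$ for all $m\geq\rho$ is $\max(\deg D,1+\deg N)$. Together with Baire's theorem, this gives the following.

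\smallskip
\noindent(K) \emph{A holomorphic function $h(z,t)$ is rational in $t$ for every $z$ if and only if it is rational in $t$ over the field generated by its Taylor coefficients in $t$.}
\smallskip

In particular, a holomorphic function that is rational in each variable separately is rational.

A pair $(x,\eta)$ is the same thing as a null line together with the coordinate $s$ of a point on it. On a small open set of such pairs, let $\Lambda$ be the field of rational functions of $s$ whose coefficients are meromorphic functions of the line. It contains $\C(x,\eta)$ and is closed under differentiation.

\begin{lemma}\label{indep}
If meromorphic functions $b_1(x),\dots,b_m(x)$ are linearly independent over $\C(x)$, then they are linearly independent over $\Lambda$.
\end{lemma}

\begin{proof}
Take a shortest relation $\sum c_jb_j=0$ over $\Lambda$, with $c_1=1$. Let $\mathcal M$ be the field of meromorphic functions of $x$. The series $b_j(x+tn(\eta))$ lie in $\mathcal M(\eta)[[t]]$. They satisfy a relation with coefficients $c_j(x+tn(\eta),\eta)$, which are rational in $t$. This is the only such relation with first coefficient $1$. Indeed, a second one would produce a shorter relation, and restricting $x$ to a generic hyperplane $s=\mathrm{const}$ would give a shorter relation over $\Lambda$. By linear algebra, the relation is therefore defined over $\mathcal M(\eta)(t)$. Setting $t=0$ gives $c_j\in\mathcal M(\eta)$.

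Write $c_j=N/D$ in lowest terms, with one coefficient of $D$ equal to $1$. The coefficients of $N$ and $D$ are the unique solution of the linear system formed by $N-c_jD=0$ and its $\eta$-derivatives. Hence they lie in $\Lambda$. They are functions of $x$ alone, and they are rational along $d$ independent null directions, so they are rational. A generic value of $\eta$ now gives a relation over $\C(x)$, which is a contradiction.
\end{proof}

\subsection{Conjugation at one point.}

Let $R$ be a finitely generated differential $\C(x)$-algebra of meromorphic functions. We assume that it contains $u$ and the elements of $F$ that occur in Proposition \ref{sep}. A \emph{conjugation} is a $\C(x)$-algebra homomorphism $\sigma$ from $R$ to the meromorphic functions on a smaller ball that commutes with derivatives.

We use two classical results. By the Ritt-Raudenbush theorem \cite{Rit}, a radical differential ideal of differential polynomials, in finitely many unknowns over a field of characteristic zero, is the radical of a finitely generated differential ideal. It is also a finite intersection of prime differential ideals. Seidenberg's theorem \cite{Sei} concerns partial differential fields $K_1\subset K_2$ that are finitely generated over $\Q$. It states that if $K_1$ consists of meromorphic functions on a domain, then $K_2$ embeds over $K_1$ in the meromorphic functions on a subdomain.

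\begin{lemma}\label{exist}
Let $K$ be a differential field with $\C(x)\subset K\subset R$ and $u\notin K$. Then some conjugation fixes $K$ and has $\sigma u\neq u$.
\end{lemma}

\begin{proof}
A conjugation fixing $K$ is a meromorphic solution of a finite differential system over $K$. The ring $\mathrm{Frac}(R)\otimes_KR$ is reduced, and $1\otimes u-u\otimes1\neq0$. So this element lies outside some minimal prime, which is a differential ideal. Hence the system has a solution with $\sigma u\neq u$ in a differential extension of $\mathrm{Frac}(R)$. Apply Seidenberg's theorem, with $K_1$ generated by $u$ and the coefficients of the system.
\end{proof}

\begin{lemma}\label{transfer}
Consider an identity on pairs or triples of points of a null line. Suppose that it is polynomial in values of elements of $R$ at these points, with rational functions as coefficients. Then it remains true when $\sigma$ is applied at one of the points.
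\end{lemma}

\begin{proof}
Call that point $x'$. Write the identity as $\sum c_jb_j(x')=0$, where the $b_j\in R$ are independent over $\C(x)$ and the $c_j$ are rational in the position of $x'$ on the line. When the $s$-coordinates of the other points are fixed generically, $c_j\in\Lambda$. By Lemma \ref{indep} all $c_j$ vanish, so $\sum c_j\,\sigma b_j(x')=0$.
\end{proof}

We must also ensure that denominators survive. Write a common denominator of the $g_j$ as $\sum a_i(x)b_i(\xi,r,\eta)$, with the $a_i$ independent over $\C(x)$ and $0\neq b_i\in R[r,\eta]$. By Lemma \ref{indep}, its conjugate at $\xi$ is nonzero if $\sigma b_1\neq0$. This holds once the inverse of a coefficient of $b_1$ is adjoined to $R$. We do the same at $x$, and for the denominator of $G$, and we always assume that $R$ has been enlarged in this way.

Let $g^\sigma$ and $\sg$ be the conjugates of $g$ at the second and the first point. By Lemma \ref{transfer}, $g^\sigma$ solves \eqref{rec}, and $\sg$ solves \eqref{rec} with $\sigma u$ in place of $u$. We shrink the ball so that $\sigma u$ is holomorphic, and we put $f=G-\sigma G$. Then
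\begin{equation}\label{f}
g_1^\sigma-g_1=f(\xi,\eta),\qquad \partial_nf=\tfrac14(\sigma u-u).
\end{equation}

\subsection{The poles of $f$.}

\begin{lemma}\label{poly}
We have $\Delta_\eta^Mf=0$. If a rational function annihilated by $\Delta_\eta^M$ has a pole along $n(\eta)\cdot p=0$, then $p\cdot p=0$.
\end{lemma}

\begin{proof}
The sequence $\psi=g^\sigma-g$ solves \eqref{rec}, is meromorphic at $r=0$, and starts with $\psi_1=f$. By induction,
\[
\psi_{j+1}=\frac{\Delta_\eta^jf}{j!\,(-4r)^j}+O(r^{1-j}).
\]
Since $\psi_{M+1}=0$, the first claim follows. For the second, put $D=n(\eta)\cdot p$. The most singular term of the equation shows that $\nabla_\eta D\cdot\nabla_\eta D$ vanishes on $D=0$. This expression equals $p\cdot p-2p_sD$.
\end{proof}

\begin{proposition}\label{nolinear}
If $\sigma u\neq u$, then $f$ has a pole along a hypersurface in the variable $\eta$ that is not of the form $n(\eta)\cdot p=0$.
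\end{proposition}

\begin{proof}
Suppose not. By \eqref{f}, $\hat f(\xi,v)=f(\xi,\eta)/r$ is nonzero. It is rational and homogeneous of degree $-1$ in the null vector $v=rn(\eta)$, so it has a pole. On a smaller ball, this pole lies on a hypersurface
\[
S=\{v\cdot p(\xi)=0\}
\]
of null pairs, where $p$ is holomorphic and has one component equal to $1$. The vector $p$ is null. This follows from Lemma \ref{poly}, or is evident if $S$ is the divisor $v_s=0$.

\emph{Step 1: the geometry of $S$.} In complex orthonormal coordinates, $U_1(\xi+v,\xi)$ is annihilated by the cyclic sums
\[
\sum_{\mathrm{cyc}(i,j,k)}\partial_{\xi_i}(v_j\partial_{v_k}-v_k\partial_{v_j}).
\]
These are the combinations of John's equations \cite{Joh} that are tangent to the cone. By Lemma \ref{transfer} they annihilate $\hat f$. The most singular term gives $\nabla_\xi(v\cdot p)\wedge v\wedge p=0$ on $S$.

Thus, for null $v\perp p$ not proportional to $p$, the form $e\mapsto v\cdot\partial_ep$ on $p^\perp$ is a multiple of $e\mapsto v\cdot e$. So $e\mapsto\partial_ep$ induces an endomorphism of $p^\perp/p$ whose adjoint has every null vector as an eigenvector. Since the null cone of $p^\perp/p$ is irreducible and spans, this endomorphism is a scalar $\mu$. Consequently $p\cdot[e,e']=0$ for vector fields $e,e'\perp p$, and $p^\perp$ is tangent to a foliation $\zeta=\mathrm{const}$.

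Let $x_1$ be the coordinate for which $p_1=1$. On a leaf we have $dp=\mu\omega$, where $\omega=dx-p\,dx_1$ has rank $d-2$. Differentiating gives $(d\mu+\mu^2dx_1)\wedge\omega=0$, so $d\mu=-\mu^2dx_1$. Either $\mu=0$ and $p$ is constant on the leaf, or $x-p/\mu$ is constant on it. Hence each leaf is a piece of a null hyperplane or of a light cone. In both cases a null line tangent to the leaf lies in it. So $S$ is the hypersurface of null pairs that lie in a common leaf.

\emph{Step 2: adapted coordinates.} On null pairs, the derivatives of $V$ of order at most $M$ are combinations of derivatives of the $g_j$ with rational coefficients. They can therefore be conjugated at either point. Choose a generic leaf. Near a generic null pair in this leaf, these conjugates have no poles other than $S$, and the leading polar coefficient of $\hat f$ does not vanish. These properties are conformally invariant by \S\ref{criterion}.

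An inversion centered at a point of a light cone, other than its vertex, turns that cone into a null hyperplane. So after a conformal change we may assume that
\[
y=(z,z^*,\hat y),\qquad y\cdot y=zz^*+\hat y\cdot\hat y,
\]
that the leaf is $z=0$, and that $\zeta=\lambda z$ with $\lambda\neq0$. We now use the functions $g_j$ of the new coordinates. Lemma \ref{transfer} still applies, since conformal maps are birational and preserve null lines.

\emph{Step 3: the leading terms.} Replace $z$ by $\varepsilon z$ at both points and expand in $\varepsilon$. The coefficient of $\varepsilon^{-i}$ in $g_j^\sigma$ or $\sg_j$ is rational and homogeneous of degree $-i$ in $(z_x,z_\xi)$. Its denominator is a power of $\lambda(x)z_x-\lambda(\xi)z_\xi$, where $\lambda$ is restricted to the leaf. For $i>0$, this coefficient and its $z^*$-derivatives therefore tend to $0$ as $z_x\to\infty$.

Let $\kappa$ be the least number such that $g_j^\sigma=O(\varepsilon^{-\kappa j})$ for all $j\geq1$. The pole of $g_1^\sigma$ shows that $\kappa\geq1$. By the conjugates of \eqref{sym}, the sequence $\sg$ gives the same number $\kappa$. Let $\Pi_j$ be the coefficient of $\varepsilon^{-\kappa j}$ in $\sg_j$. By \eqref{sym} again, the corresponding coefficient in $g_j^\sigma(x,\xi)$ is $(-1)^j\Pi_j(\xi,x)$. We have $\Pi_0=1$ and $\Pi_j=0$ for $j>M$, and $\Pi_j\neq0$ for some $j\geq1$. In the limit, the null condition $v_w=v_{\hat y}\cdot v_{\hat y}/r$ does not involve $z$ or $z^*$.

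Suppose that $\kappa=1$. The leading part of \eqref{rec}, with derivatives taken in the first point, is
\[
(\partial_s+r^{-1}v_y\cdot\nabla_y)\Pi_{j+1}=\partial_z\partial_{z^*}\Pi_j .
\]
If $\Pi_{j+1}$ is polynomial in $z_x^*$, then $\partial_z\partial_{z^*}^m\Pi_j=0$ for large $m$. For $j\geq1$, the decay in $z_x$ then gives $\partial_{z^*}^m\Pi_j=0$. By descending induction, every $\Pi_j$ is polynomial in $z_x^*$. The same argument applied to $g^\sigma$ shows that it is polynomial in $z_\xi^*$.

\emph{Step 4: the contradiction.} Apply $\sigma$ at the middle point $x'=(1-\theta)x+\theta\xi$ of \eqref{comp}. The left side is unchanged and stays bounded as $\varepsilon\to0$. The operator $\nabla_w$ does not lower the order in $\varepsilon$, and $\Delta_y=4\varepsilon^{-1}\partial_z\partial_{z^*}+\Delta_{\hat y}$. We take the coefficient of $\varepsilon^{-\kappa N}$ for $N\geq1$.

If $\kappa>1$, we obtain $\sum_{i+j=N}(-1)^i\Pi_i(x',x)\Pi_j(x',\xi)=0$. This is false when $N$ is twice the largest index of a nonzero $\Pi_j$.

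If $\kappa=1$, we obtain
\[
\sum_{i+j+l=N}(-1)^i\frac{\tau^l}{l!}(\partial_z\partial_{z^*})^l\big[\Pi_i(x',x)\Pi_j(x',\xi)\big]=0,
\]
with derivatives taken in $x'$. Let $b$ be the largest total degree of a nonzero $\Pi_j$ in its two variables $z^*$. Let $k$ be the largest index at which this degree occurs, so that $k\geq1$. Take $N=2k$, and consider the part of degree $2b$ in $(z_x^*,z_\xi^*)$. Only the term with $l=0$ and $i=j=k$ contributes. Its contribution is nonzero, because each of the pairs $(x',x)$ and $(x',\xi)$ ranges over an open set. This is again a contradiction.
\end{proof}

\section{Proof of Rationality}\label{rationality}

\subsection{The potential is algebraic.}

Over a finite extension of $F$, we split the denominator of $G$ into absolutely irreducible factors $D_i$. After an auxiliary linear change of $\eta$, each $D_i$ is monic in $\eta_1$. The partial fraction expansion in this variable is
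\[
G=G_\infty+\sum_iG_i,\qquad G_i=\frac{N_i}{e_iD_i^{m_i}},\qquad \deg_{\eta_1}N_i<\deg_{\eta_1}D_i^{m_i}.
\]
Here $G_\infty$ is polynomial in $\eta_1$, and $G_i$ is in lowest terms. The polynomial $e_i$ does not involve $\eta_1$ and has one coefficient equal to $1$.

We call $D_i$ \emph{linear} if it has the form $n(\eta)\cdot p$. The nonconstant polynomials of this form are irreducible. So if $D_i$ is not linear, the vectors $n(\eta)$ with $D_i=0$ span $\C^d$. The next proof propagates algebraicity along chains of lines, much as one does along Segre varieties in Webster's theorem \cite{Web}.

\begin{lemma}\label{nonlinear}
If $D_i$ is not linear, the coefficients of $D_i$, $e_i$ and $N_i$ are algebraic functions of $x$.
\end{lemma}

\begin{proof}
We write $D,e,N,m$ for $D_i,e_i,N_i,m_i$, and $c(x)$ for the vector of coefficients. On a smaller ball $c$ is holomorphic, and the properties listed above hold for each fixed $x$. Call $(x,\eta)$ \emph{good} if $D$ vanishes there, while $\partial_{\eta_1}D$, $N$, $e$ and the denominator of $G-G_i$ do not. For each $x$, the vectors $n(\eta)$ with $(x,\eta)$ good span $\C^d$.

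We first show that $c$ is rational on the line $x^t=x^0+tn(\eta^0)$ through a good point $(x^0,\eta^0)$. Near that point write $G=h/D^m$, with $h$ holomorphic. Let $h_t(\eta)$ and $\rho_t(\eta)$ be the values of $h$ and $D$ at $(x^t-tn(\eta),\eta)$. Their Taylor coefficients at $\eta^0$ are polynomials in $t$. Since $\partial_nG$ is holomorphic, $G(x^t,\cdot)-h_t/\rho_t^m$ is holomorphic at $\eta^0$ for small $t$.

By irreducibility, $D(x^t,\cdot)$ is, up to a scalar, the only polynomial of at most its degree that is divisible by $\rho_t$ at $\eta^0$. Next, $(e,N)$ is, up to a scalar, the only pair subject to the given degree bounds with
\[
N\equiv e\,h_t\,(D/\rho_t)^m\pmod{\rho_t^m}.
\]
Indeed, for a second pair $(\tilde e,\tilde N)$, the polynomial $\tilde eN-e\tilde N$ is divisible by $D^m$, so it vanishes because of its degree in $\eta_1$. Solving these two linear systems in turn, each with coefficients rational in $t$, shows that $c(x^t)$ is rational in $t$.

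This line belongs to a local foliation by such lines, parametrized by $x+tn(\eta(x))$ with $x$ in a hyperplane $s=\mathrm{const}$. The Jacobian matrix of this parametrization is polynomial in $t$. By (K), all derivatives of $c$ are therefore rational on the line as well.

Choose good points $(x^0,\eta^1),\dots,(x^0,\eta^d)$ with the $n(\eta^j)$ independent. Continue them to good points $(x,\eta^j(x))$ by varying only the component $\eta_1$, so that $\eta^j(x)$ is algebraic over $\C(c(x))$. Define
\[
\Phi_0=x^0,\qquad \Phi_j(t_1,\dots,t_j)=\Phi_{j-1}+t_j\,n(\eta^j(\Phi_{j-1})).
\]
Suppose that $\Phi_{j-1}$ and all $(\partial^\alpha c)\circ\Phi_{j-1}$ are algebraic. Then $\Phi_j$ is algebraic. Each $(\partial^\alpha c)\circ\Phi_j$ is rational in $t_j$ and has algebraic Taylor coefficients in $t_j$, so it is algebraic by (K). By induction, $\Phi_d$ and $c\circ\Phi_d$ are algebraic. Since $\Phi_d$ is locally invertible at $0$, the function $c$ is algebraic.
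\end{proof}

\begin{proposition}\label{algebraic}
A Huygens potential is an algebraic function.
\end{proposition}

\begin{proof}
Let $K$ be generated over $\C(x)$ by the coefficients in Lemma \ref{nonlinear}. It is a finite extension of $\C(x)$, hence a differential field. Let $R$ contain all the coefficients in the partial fraction expansion. If $u\notin K$, Lemma \ref{exist} gives a conjugation $\sigma$ that fixes $K$ and moves $u$. The fractions $G_i$ with $D_i$ not linear cancel in $f=G-\sigma G$. No factor independent of $\eta_1$ gives a pole of $f$, since the denominators of $G$ and $\sigma G$ are monic in $\eta_1$. So all poles of $f$ are linear, which contradicts Proposition \ref{nolinear}.
\end{proof}

\subsection{Bounds on the singularities.}

At a generic point of an algebraic hypersurface $\rho=0$, each branch of $u$ has a Puiseux expansion in $\rho$. The hypersurface is called \emph{null} if $\nabla\rho\cdot\nabla\rho=0$ on it.

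\begin{lemma}\label{bounds}
The leading exponent $\alpha$ of any branch of $u$ satisfies $\alpha\geq-2$. On a null hypersurface it satisfies $\alpha\geq-1$. On a generic null line $x+tn$, every branch is $O(1/t)$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Suppose that a family of solutions of \eqref{diag} has the form $\varepsilon^\beta(h+o(1))$ as $\varepsilon\to0$, uniformly on a complex open set, with $h\neq0$. Then $\beta\geq0$, for otherwise the left side of \eqref{diag} would dominate. Put the origin at a generic point of the hypersurface. The family $\varepsilon^2u(\varepsilon x)$ has $\beta=2+\alpha$, which gives the first bound.

A null hypersurface can be written as $s=\psi(w,y)$, with $\psi$ and $d\psi$ vanishing at $0$ and $4\psi_w=-\nabla_y\psi\cdot\nabla_y\psi$. Differentiating in $y$ gives a homogeneous linear differential equation for $\nabla_y\psi(w,0)$. Hence $\psi=O(|y|^2)$. We use the scaling of Penrose's plane wave limit \cite{Pen}. The family $\varepsilon^2u(w,\varepsilon^2s,\varepsilon y)$ solves \eqref{diag} and has $\beta=2+2\alpha$, which gives the second bound.

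Finally, apply the second bound to the inverted potential along the light cone of the origin. It gives $u=O(1/(x\cdot x))$ at infinity on a generic null line, and $x\cdot x$ has degree one in $t$.
\end{proof}

\subsection{The potential is rational.}

\begin{theorem}\label{rational}
A holomorphic Huygens potential is rational, and so are the $g_j$. More precisely, $u$ is a finite sum of terms $\ip AX^{-2}$, where $X=(1,x,x\cdot x)$ and the vectors $A\in\C^{d+2}$ are non-null and pairwise non-proportional.
\end{theorem}

\begin{proof}
By Proposition \ref{algebraic} we may take $R=F$. Let $\sigma$ be any conjugation. Expand $f$ in a Puiseux series along a hypersurface $\rho=0$. Suppose that some exponent is not a non-negative integer, and let $f_\alpha\rho^\alpha$ be the first such term. The first such term of $\partial_nf$ is $\alpha f_\alpha\,(n\cdot\nabla\rho)\rho^{\alpha-1}$. By \eqref{f} it does not depend on $\eta$, so $f_\alpha$ is a multiple of $1/(n(\eta)\cdot\nabla\rho)$. Since $\Delta_\eta^Mf_\alpha=0$, Lemma \ref{poly} shows that the hypersurface is null. (If $n(\eta)\cdot\nabla\rho$ is constant in $\eta$, then $\nabla\rho$ is null as well.)

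So $\sigma u-u$ is singular only along null hypersurfaces. A generic null line meets these transversally at generic points. On such a line $f$ is an algebraic function. By \eqref{f} and Lemma \ref{bounds}, its differential has at most simple poles on its compact Riemann surface. An exact differential has no simple poles, so $f$ is constant on the line, and $\sigma u=u$. Lemma \ref{exist} now gives $u\in\C(x)$. By Proposition \ref{sep}, $G$ and the $g_j$ are rational too.

By \eqref{G}, $u$ has no residues on generic null lines. This plays the role of the zero-residue lemma of \cite{BerVes98}. It excludes simple poles, so by Lemma \ref{bounds} every pole of $u$ is double and lies on a non-null hypersurface $\Sigma$. Near a generic point of $\Sigma$, write $u=\rho^{-2}$. The residue in the direction $n$ is $-\partial_n^2\rho/(\partial_n\rho)^3$. Hence on $\Sigma$ the Hessian of $\rho$ is a multiple $\mu$ of the metric.

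From $d(\nabla\rho)=\mu\,dx$ on $\Sigma$ we get $d\mu\wedge dx=0$. So $\mu$ is constant, and $\nabla\rho=\mu x+b$ on $\Sigma$. It follows that $\rho$ agrees up to $O(\rho^3)$ with a polynomial $\frac\mu2\,x\cdot x+b\cdot x+c$, which we write as $\ip AX$. On $\Sigma$ we have $\ip AA=\nabla\rho\cdot\nabla\rho\neq0$, and $u-\ip AX^{-2}$ is regular along $\Sigma$. Subtracting all these terms from $u$ leaves a polynomial. It tends to zero along generic null lines, so it vanishes.
\end{proof}

\section{Hadamard's Problem}\label{problem}

\subsection{The locus equations.}

The local argument below adapts those of Duistermaat and Gr\"unbaum \cite{DuiGru} and of \cite[Theorem 2.2]{CFV} to solutions carried by a cone.

\begin{proposition}\label{islocus}
A holomorphic Huygens potential equals $u_\A(1,x,x\cdot x)$ for a locus configuration $\A\subset\C^{d+2}$.
\end{proposition}

\begin{proof}
Take a vector $A$ from Theorem \ref{rational}. The group $O(d+2,\C)$ acts by conformal maps, so we may assume that $\ip AX$ is a multiple of $y_1$. Then
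\[
u=c\,y_1^{-2}+\sum_{l\geq0}u^{(l)}y_1^l
\]
for a constant $c\neq0$. Fix a generic $\xi$ and expand
\[
r^{-M-1}\sum_jg_j\chi_j(\varphi)=\sum_{i\geq-m}\psi^{(i)}y_1^i,\qquad \psi^{(-m)}\neq0 .
\]
Each $\psi^{(i)}$ is a finite combination of the $\chi_j(\varphi_0)$, where $\varphi_0=\varphi|_{y_1=0}$. The integer $m$ is the largest pole order of the $g_j$ on $y_1=0$, so $m\geq0$ because $g_0=1$. With $\Delta'=\Delta-\partial_{y_1}^2$, the wave equation reads
\begin{equation}\label{frob}
\big(i(i-1)-c\big)\psi^{(i)}=-\Delta'\psi^{(i-2)}+\sum_{l\geq0}u^{(l)}\psi^{(i-2-l)} .
\end{equation}
The case $i=-m$ gives $c=m(m+1)$, so $m\geq1$. The factor on the left is then negative for $-m<i\leq m$, and it vanishes for $i=m+1$.

Suppose that the first nonzero odd coefficient of $u$ is $u^{(2q-1)}$, with $q\leq m$. Since $\xi$ is generic, it does not vanish identically on $\varphi_0=0$. On the most singular term, $-\Delta'$ acts by $a\chi_j\mapsto ab\chi_{j-2}$, where $b=(\partial_{y_1}\varphi)^2|_{y_1=0}\neq0$. Let $a\chi_j$ be the most singular term of $\psi^{(-m)}$. Induction in \eqref{frob} gives $\psi^{(-m+2k+1)}=0$ for $k<q$, and it gives the following most singular terms:
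\begin{align*}
\psi^{(-m+2k)}&:\quad \alpha_k(-b)^ka\,\chi_{j-2k} &&(0\leq k\leq m),\\
\psi^{(-m+2k+1)}&:\quad -\beta_k(-b)^{k-q}u^{(2q-1)}a\,\chi_{j-2(k-q)} &&(q\leq k<m),
\end{align*}
where $\alpha_k$ and $\beta_k$ are positive constants. For $i=m+1$, the most singular term on the right of \eqref{frob} is then a positive multiple of $(-b)^{m-q}u^{(2q-1)}a\,\chi_{j-2(m-q)}$. But the left side vanishes. This contradiction shows that $u^{(1)}=u^{(3)}=\dots=u^{(2m-1)}=0$.

Thus $u=u_\A(1,x,x\cdot x)$ with positive integer multiplicities. Assume that \eqref{locus} holds for the indices less than $q$, where $q\leq m$. Then $u^{(2q-1)}$ is a nonzero multiple of the left side of \eqref{locus}, restricted to a section of the null cone of $A^\perp$. So that sum vanishes on this cone. Non-proportional linear forms on $A^\perp$ cut out distinct irreducible divisors on the cone. Hence the terms with proportional denominators cancel among themselves, and the sum vanishes on all of $A^\perp$.
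\end{proof}

\subsection{The admissible dimensions.}\label{dimension}

Let $\A\subset\C^{d+2}$ be a locus configuration, and let $\tilde L=\tilde\Delta-u_\A$, where $\tilde\Delta$ is the Laplacian of $\C^{d+2}$. By \cite[Theorems 1.1, 2.3 and 3.1]{CFV}, there is a Baker-Akhiezer function
\[
\Psi=(1+P_1+\dots+P_\ell)\,e^{\ip X\Xi},\qquad \tilde L\Psi=\ip\Xi\Xi\Psi,\qquad \ell\leq\sum m_A .
\]
Each $P_\nu(X,\Xi)$ is rational, symmetric, and homogeneous of degree $-\nu$ in each argument. Its poles lie on the hyperplanes $\ip AX=0$ and $\ip A\Xi=0$. We call the last index with $P_\ell\neq0$ the \emph{length} $\ell(\A)$. By Euler's identity, the functions $\tilde U_\nu=2^\nu P_\nu$ satisfy
\[
(\partial_{X-\Xi}+\nu)\tilde U_\nu=-\partial_\Xi\tilde U_\nu=\tilde L\tilde U_{\nu-1},
\]
with all derivatives taken in $X$. So they are the Hadamard coefficients of $\tilde L$.

\begin{proposition}\label{length}
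The function $u_\A(1,x,x\cdot x)$ is a Huygens potential if and only if $\ell(\A)\leq M$. In that case $\A$ spans a space of dimension at most $M$.
\end{proposition}

\begin{proof}
For null $\Xi$, put $\tilde\Gamma=-2\ip X\Xi$. The relations above give
\[
\tilde L\sum_{\nu=0}^Mc_\nu\tilde U_\nu\tilde\Gamma^{\nu-M-1}=c_M\tilde\Gamma^{-1}(\partial_{X-\Xi}+M+1)\tilde U_{M+1}.
\]
Restrict to $X=(1,x,x\cdot x)$ and $\Xi=(1,\xi,\xi\cdot\xi)$. Then $\tilde\Gamma=\Gamma$, and on functions homogeneous of degree $-M-1$ the operator $\tilde\Delta$ restricts to $\Delta$ \cite{Dir}. Also, $X$ is affine along null lines. Comparison with \eqref{LV}, using the uniqueness of $V$, shows that $U_{M+1}=\tilde U_{M+1}$ on null pairs.

Put $\nu=M+1$. Then \eqref{crit} says that $\tilde U_\nu$ vanishes on the irreducible variety $\mathcal I$ of pairs $(X,\Xi)$ that span an isotropic plane. This certainly holds if $\ell(\A)\leq M$. Conversely, assume that it holds. We must show that $\tilde U_\nu$ vanishes identically, since then all the later coefficients vanish too.

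Consider the connected set of pairs whose real segment misses the hyperplanes. There the recursion writes $\tilde U_\nu$ as a finite sum of integrals. Each integrand is a bounded weight times a product of at most $\nu$ negative powers of forms $\ip A\cdot$, evaluated at points of the segment. Let $Z_W$ be the sum of the terms whose vectors $A$ span the space $W$. Then
\[
\tilde U_\nu=\sum_{1\leq\dim W\leq\nu}Z_W,
\]
and $Z_W$ depends only on the restrictions of $\ip\cdot X$ and $\ip\cdot\Xi$ to $W$.

Fix $W$, and take a generic pair in $\mathcal I$ with a short segment. Its plane meets each space $W+\C A$ only in $0$. The conormal vectors of $\mathcal I$ are pairs of vectors in this plane. So the restriction map $\mathcal I\to W^*\times W^*$ is a submersion at our pair.

Let $Y$ be the orthogonal complement of $W+\C X+\C\Xi$. The form on $W+\C X+\C\Xi$ has rank at least $4$ if $\dim W\geq2$, and at least $2$ if $\dim W=1$. Since $d+2=2\nu+4\geq8$, the form on $Y$ has rank at least $4$ in both cases. The null cone of $Y$ is therefore irreducible and spans $Y$. Hence it contains a vector $N$ with $\ip AN\neq0$ for every $A\in\A\setminus W$.

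We have $\tilde U_\nu(X+tN,\Xi+tN)=0$. As $t\to\infty$, every term that involves a vector outside $W$ tends to zero. Thus $\sum_{W'\subset W}Z_{W'}$ vanishes at our pair. By the submersion property it vanishes identically. Induction on $\dim W$ gives $Z_W=0$ for all $W$, so $\tilde U_\nu=0$.

Finally, suppose that $A_1,\dots,A_\nu\in\A$ are independent, and let $W$ be their span. Only the top part $\tilde U_1^\nu/\nu!$ contributes to $Z_W$, so
\[
Z_W=\sum_{\mathcal B}\prod_{A\in\mathcal B}\frac{-m_A(m_A+1)\ip AA}{\ip AX\ip A\Xi},
\]
where $\mathcal B\subset\A$ runs over the bases of $W$. Put $\ip{A_j}X=t^j$ and $\ip{A_j}\Xi=t^{-j}$, and let $t\to\infty$. For every other $A\in\A\cap W$, the product $\ip AX\ip A\Xi$ tends to infinity. So exactly one term survives, which contradicts $Z_W=0$.
\end{proof}

\subsection{Smooth potentials and the classification.}\label{smooth}

\begin{lemma}\label{analytic}
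A smooth complex-valued potential on an open subset of Minkowski space that satisfies \eqref{crit} near the diagonal is real analytic.
\end{lemma}

\begin{proof}
The Taylor coefficients of $U_{M+1}(\xi+rn(\eta),\xi)$ in $(r,\eta)$ are differential polynomials over $\Q$. The radical differential ideal $J$ that they generate annihilates $u$. It is a finite intersection of prime differential ideals. By Seidenberg's theorem, each of these has a meromorphic generic zero, and this zero is rational by Theorem \ref{rational}. Hence there is $m_0$ such that, for $m\geq m_0$, the coefficients in $e$ of
\[
H_m=\det\big(\partial_e^{\,i+j}u/(i+j)!\big)_{0\leq i,j\leq m}
\]
belong to $J$. So these determinants vanish for our smooth $u$.

Take a segment with direction $e$ on which $u\not\equiv0$. Let $\rho$ be least such that $H_m\equiv0$ on the segment for all $m\geq\rho$. On a maximal interval where $H_{\rho-1}\neq0$, the equation $H_\rho=0$ is a regular analytic differential equation. There $u$ is analytic, and hence rational by Kronecker's criterion. At an end point inside the segment, this rational function is regular and has the same Taylor series as $u$. The degrees of its numerator and denominator do not depend on the base point, so $H_{\rho-1}\neq0$ at the end point too. Thus $u$ is rational on the whole segment.

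At any point, Kronecker's criterion over the field $\C(e)$ shows that the Taylor series of $u$ is rational, and hence convergent. Its sum agrees with $u$ along every short segment issuing from that point.
\end{proof}

\begin{theorem}\label{main}
Let $d\geq4$ be even, and let $u$ be a smooth complex-valued function on a connected open subset of $d$-dimensional Minkowski space. Then $\Box+u$ satisfies Huygens' principle near every point if and only if
\[
u(x)=\sum_{A\in\A}\frac{m_A(m_A+1)\ip AA}{\ip AX^2},\qquad X=(1,x,x\cdot x),
\]
for a possibly empty locus configuration $\A\subset\C^{d+2}$ with $\ell(\A)\leq(d-4)/2$.

In that case a complex conformal map transforms $u$ into the potential $u_\A(x_1,\dots,x_{d-2})$ of a locus configuration in the space variables, of rank at most $(d-4)/2$.
\end{theorem}

\begin{proof}
For $d=4$ both conditions say that $u=0$. For $d\geq6$, the equivalence follows from Hadamard's criterion, Lemma \ref{analytic}, and Propositions \ref{islocus} and \ref{length}. The span of $\A$ has dimension at most $M$, so it embeds isometrically in the space of the variables $y$, which has dimension $2M+2$. By Witt's theorem, this embedding extends to an element of $O(d+2,\C)$.
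\end{proof}

\section{Conclusions}\label{conclusions}

Huygens' principle for $\Box+u$ gives a terminating solution of a linear recursion along light rays. The space of such solutions is defined over the differential field of $u$ at either end of the ray. We used this fact to conjugate the potential at one end alone, and we showed that no conjugation can move it. Rationality follows, with no assumption on the time dependence of $u$, its analyticity or its singularities.

The resulting classification is conformally invariant. The poles of a Huygens potential lie on non-null hyperplanes and pseudospheres, and these form a linear locus configuration in two more dimensions. The Hadamard series of $u$ need not terminate, but that of $u_\A$ does, and its length decides in which dimensions the principle holds. Up to complex conformal maps, the construction of \cite{CFV} therefore gives all Huygens operators of the form \eqref{op}.

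We have not attempted to list the solutions of the algebraic system \eqref{locus}. Operators with first order terms, and metrics that are not conformally flat, also lie outside the scope of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{Ber} Yu. Berest, \emph{Solution of a restricted Hadamard problem on Minkowski spaces}, Comm. Pure Appl. Math. 50 (1997).

\bibitem{BerLou} Yu. Berest, I. Loutsenko, \emph{Huygens' principle in Minkowski spaces and soliton solutions of the Korteweg-de Vries equation}, Comm. Math. Phys. 190 (1997), arXiv:solv-int/9704012.

\bibitem{BerVes94} Yu. Berest, A. P. Veselov, \emph{Hadamard's problem and Coxeter groups: new examples of Huygens' equations}, Funct. Anal. Appl. 28 (1994), 3--12.

\bibitem{BerVes98} Yu. Berest, A. P. Veselov, \emph{On the singularities of potentials of exactly soluble Schr\"odinger equations and on Hadamard's problem}, Russian Math. Surveys 53 (1998), 208--209.

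\bibitem{CFV} O. A. Chalykh, M. V. Feigin, A. P. Veselov, \emph{Multidimensional Baker-Akhiezer functions and Huygens' principle}, Comm. Math. Phys. 206 (1999), arXiv:math-ph/9903019.

\bibitem{ChaVes} O. A. Chalykh, A. P. Veselov, \emph{Locus configurations and $\vee$-systems}, arXiv:math-ph/0105003.

\bibitem{Dir} P. A. M. Dirac, \emph{Wave equations in conformal space}, Ann. of Math. 37 (1936).

\bibitem{DuiGru} J. J. Duistermaat, F. A. Gr\"unbaum, \emph{Differential equations in the spectral parameter}, Comm. Math. Phys. 103 (1986).

\bibitem{FGK} F. Fathizadeh, A. Ghorbanpour, M. Khalkhali, \emph{Rationality of spectral action for Robertson-Walker metrics}, J. High Energy Phys. (2014).

\bibitem{Gun} P. G\"unther, \emph{Huygens' Principle and Hyperbolic Equations}, Academic Press, 1988.

\bibitem{Had} J. Hadamard, \emph{Lectures on Cauchy's Problem in Linear Partial Differential Equations}, Yale University Press, 1923.

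\bibitem{Joh} F. John, \emph{The ultrahyperbolic differential equation with four independent variables}, Duke Math. J. 4 (1938).

\bibitem{Lag} J. E. Lagnese, \emph{A solution of Hadamard's problem for a restricted class of operators}, Proc. Amer. Math. Soc. 19 (1968).

\bibitem{LagSte} J. E. Lagnese, K. L. Stellmacher, \emph{A method of generating classes of Huygens' operators}, J. Math. Mech. 17 (1967).

\bibitem{Mat} M. Mathisson, \emph{Le probl\`eme de M. Hadamard relatif \`a la diffusion des ondes}, Acta Math. 71 (1939).

\bibitem{Pen} R. Penrose, \emph{Any space-time has a plane wave as a limit}, in: Differential Geometry and Relativity, Reidel, 1976.

\bibitem{Rit} J. F. Ritt, \emph{Differential Algebra}, Amer. Math. Soc., 1950.

\bibitem{Sei} A. Seidenberg, \emph{Abstract differential algebra and the analytic case}, I and II, Proc. Amer. Math. Soc. 9 (1958) and 23 (1969).

\bibitem{Ste} K. L. Stellmacher, \emph{Eine Klasse huyghenscher Differentialgleichungen und ihre Integration}, Math. Ann. 130 (1955).

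\bibitem{Web} S. M. Webster, \emph{On the mapping problem for algebraic real hypersurfaces}, Invent. Math. 43 (1977).

\end{thebibliography}

\end{document}
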